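# Exact asymptotic risk of the maximum likelihood estimator of a convex region observed with noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The convex hull of random points in a smooth convex body misses an expected volume that is asymptotically proportional to the affine surface area of the body. When membership of the body is observed with noise, only rates of convergence have been available. We obtain exact first-order asymptotics for the maximum likelihood estimator over all convex sets. In dimensions two and three, its expected symmetric-difference error is asymptotic to $\rho\,\Omega(K)n^{-2/(d+1)}$, where $\Omega(K)$ is the affine surface area and $\rho$ depends only on the dimension and the noise. This holds, in particular, for Gaussian noise of any variance. In higher dimensions, the same law is proved for generic noise distributions. A corresponding law for the expected log-likelihood ratio holds in every dimension.

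**Keywords:** affine surface area; change region; convex set estimation; likelihood ratio; random polytope; superadditivity

## 1. Introduction

In a change-region model, a response is recorded at each of $n$ locations in $\mathbb R^d$. The response has one distribution inside an unknown set $K$ and another outside it. We study the case in which $K$ is convex. Such models arise in image reconstruction (Korostelev and Tsybakov (1993)), in edge estimation (Mammen and Tsybakov (1995)) and in estimating the support of a regression function (Brunel (2013)). Brunel (2018) surveys the subject.

Our aim is to find the exact asymptotic risk of the maximum likelihood estimator of $K$ in the following model. Let $D\subset\mathbb R^d$, $d\ge2$, be a convex body of volume one, and let $K$ be a convex body in its interior. The pairs $(X_i,Y_i)$, $1\le i\le n$, are independent, and $X_i$ is uniform on $D$. Given $X_i$, the response $Y_i$ has density $f_1$ if $X_i\in K$ and density $f_0$ otherwise.

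If the responses reveal membership of $K$ without error, the natural estimator is the convex hull of the points in $K$. Rényi and Sulanke (1963, 1964) found its asymptotic risk in the plane. Bárány (1992) and Schütt (1994) showed that in every dimension the risk is $\{c_d\,\Omega(K)+o(1)\}n^{-2/(d+1)}$. Here $c_d$ depends only on $d$, and
$$
\Omega(K)=\int_{\partial K}\kappa^{1/(d+1)}\,d\mathcal H^{d-1}
$$
is the affine surface area, $\kappa$ being the Gauss curvature.

For noisy responses, Mammen and Tsybakov (1995) attain the minimax rate $n^{-2/(d+1)}$ by maximizing over a finite net. Brunel (2013) studies polytopal sieves. Han (2021) proves that the unrestricted estimator attains the minimax rate, although his theorem excludes the critical case $d=3$. These results bound the worst-case risk. To our knowledge, it has not been shown in any dimension that the normalized risk converges at a given body, or how it depends on that body.

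There are two difficulties in passing to noisy data. First, the facets of a convex hull are characterized by empty caps, which leads to integral formulas for its risk. The maximum likelihood estimator has no such description, because it solves a global optimization problem with weights of both signs.

Second, convergence of the optimal value of a random optimization problem does not imply convergence of the error of the optimizer. Two kinds of boundary could have the same likelihood per unit area and different errors. This possibility has to be excluded.

We meet the first difficulty with a local modification of convex sets that corrects errors in one place without creating errors elsewhere. It gives local error bounds and allows the optimization to be split into pieces. For the second, we adapt the argument of Imry and Ma (1975) and Aizenman and Wehr (1990) that disorder prevents phase coexistence in at most two dimensions. The boundary of $K$ has dimension $d-1$, so this settles the problem for $d=2,3$. For $d\ge4$, the risk is obtained outside an exceptional set of noise distributions.

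Section 2 states the results and the main lemmas. Section 3 treats Gaussian errors, and Section 4 describes what remains open. Local coordinates are introduced in Appendix A, and the proofs are completed in Appendix B.

## 2. Asymptotic theory

Let $W_i=\log\{f_1(Y_i)/f_0(Y_i)\}$, which we call the score of observation $i$. Up to an additive constant, the log-likelihood of a closed convex set $C\subset D$ is
$$
T(C)=\sum_{i:X_i\in C}W_i .
$$
Choose a maximizer, and let $\hat K_n$ be the convex hull of the design points that it contains. This is again a maximizer.

Write $P_1$ and $P_0$ for the laws of $W_i$ given $X_i\in K$ and $X_i\notin K$. Only these laws enter the analysis, so the results also cover other scores, such as the least squares score $Y_i-1/2$.

Define the marks $\xi_i=-W_i$ for $X_i\in K$ and $\xi_i=W_i$ otherwise, and let $S(A)=\sum_{i:X_i\in A}\xi_i$. Then $T(C)-T(K)=S(C\triangle K)$. Put
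$$
\Lambda_n=T(\hat K_n)-T(K),\qquad N_n=\#\{i:X_i\in\hat K_n\triangle K\},\qquad \beta=\frac{d-1}{d+1}.
$$
Volume is denoted by $|\cdot|$, and $c,c'$ are positive constants whose values may change.

**Assumption 2.1.** The boundary of $K$ is of class $C^2$ and has positive Gauss curvature.

This is the usual setting for random polytopes in smooth bodies. The estimator makes no use of the smoothness.

**Assumption 2.2.** The mean of $P_1$ is positive, the mean of $P_0$ is negative, and $\int e^{t|w|}P_j(dw)<\infty$ for $j=0,1$ and some $t>0$.

Thus the marks have negative means on both sides of the boundary. For likelihood scores, these means are negative Kullback–Leibler distances, so the sign conditions only require that $f_0$ and $f_1$ differ.

**Assumption 2.3.** The laws $P_0$ and $P_1$ have positive, continuously differentiable densities on $\mathbb R$.

Under this assumption, $\hat K_n$ is almost surely unique. Assumptions 2.2 and 2.3 hold for a shift in a normal mean.

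**Theorem 2.1 (Likelihood ratio).** *Under Assumptions 2.1 and 2.2, for every $d\ge2$,*
$$
n^{-\beta}E\Lambda_n\to\lambda\,\Omega(K),
$$
*where $\lambda\in[0,\infty)$ depends only on $d,P_0,P_1$. If $P_1((-\infty,0))>0$, then $\lambda>0$.*

**Theorem 2.2 (Risk).** *Let $d\in\{2,3\}$. Under Assumptions 2.1–2.3, there are constants $\rho,\nu\in(0,\infty)$, depending only on $d,P_0,P_1$, such that*
$$
n^{2/(d+1)}E|\hat K_n\triangle K|\to\rho\,\Omega(K) \tag{1}
$$
*and*
$$
n^{-\beta}EN_n\to\nu\,\Omega(K). \tag{2}
$$

For the next result, let $\mathcal G$ be the Banach space, with the $C^1$ norm, of pairs $g=(g_0,g_1)$ of continuously differentiable functions that vanish at infinity together with their derivatives.

**Theorem 2.3 (Higher dimensions).** *Let $d\ge4$.*

*(I) Let $f_0$ and $f_1$ be the $N(0,\sigma^2)$ and $N(1,\sigma^2)$ densities. For all but countably many $\sigma>0$, (2) holds for every $K$ satisfying Assumption 2.1.*

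*(II) Let $P_0,P_1$ satisfy Assumptions 2.2 and 2.3, and let $P_j^g$ be the image of $P_j$ under $w\mapsto w+g_j(w)$. For all $g$ in a dense $G_\delta$ subset of a ball about zero in $\mathcal G$, both (1) and (2) hold for the score laws $P_0^g,P_1^g$ and every $K$ satisfying Assumption 2.1.*

The proofs use a local model for the boundary. Its parabolic scaling is familiar from work on random convex hulls; see Calka, Schreiber and Yukich (2013) and Calder and Smart (2020).

Let $m=d-1$, let $V\subset\mathbb R^m$ be open and convex, and let $q$ be a $C^2$ function on $V$ with
$$
aI\le q''\le a^{-1}I,\qquad 0<a\le1.
$$
Set $\gamma=a/128$. A function $\varphi:V\to\mathbb R$ is *admissible* if $q+\varphi$ is convex. The graph of $q$ represents the true boundary, and that of $q+\varphi$ a candidate. With $z$ denoting height above the true boundary, the error set of the candidate is
$$
[\varphi]=\{(x,z):z\ge\varphi(x)\}\,\triangle\,\{(x,z):z\ge0\}.
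$$
An admissible $\tilde\varphi$ is a *reduction* of $\varphi$ if $\tilde\varphi(x)$ lies between $0$ and $\varphi(x)$ for all $x$. In that case $[\tilde\varphi]\subset[\varphi]$. Below, $B(x,r)$ is the open ball with centre $x$ and radius $r$.

**Lemma 2.1.** *Let $\varphi$ be admissible and let $\Gamma\subset V$ be finite. Suppose that positive numbers $r_x$ satisfy*
$$
|\varphi(y)|\le\gamma r_x^2+\gamma|y-x|^2,\qquad x\in\Gamma,\ y\in V.
$$
*Then $\varphi$ has a reduction that vanishes on $V\cap\bigcup_{x\in\Gamma}B(x,2r_x)$ and equals $\varphi$ outside $\bigcup_{x\in\Gamma}B(x,4r_x)$.*

Now consider random points in $V\times(-z_0,z_0)$, where $0<z_0\le\infty$, whose mean measure is Lebesgue measure. They may be the restriction of either a Poisson process or an independent, identically distributed sample. Give them independent scores, with law $P_1$ for $z\ge0$ and $P_0$ for $z<0$, and define marks and $S$ as before.

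An admissible $\varphi$ with $\|\varphi\|_\infty<z_0$ is *nearly optimal* if
$$
S([\varphi]\setminus[\tilde\varphi])\ge-1
$$
for every reduction $\tilde\varphi$ that equals $\varphi$ outside a compact subset of $V$.

**Lemma 2.2.** *Under Assumption 2.2, there are random variables $M(x)\ge d$, $x\in V$, with $P\{M(x)>t\}\le c'e^{-ct}$, such that every nearly optimal $\varphi$ satisfies*
$$
|\varphi(y)|\le M(x)+\gamma|y-x|^2,\qquad y\in V, \tag{3}
$$
*whenever $\operatorname{dist}(x,V^c)>4(\|\varphi\|_\infty/\gamma)^{1/2}$. The constants depend only on $a,d,P_0,P_1$. The same variables $M(x)$ remain valid if the marks are decreased.*

The proof compares a negative drift, linear in the size of the error, with a uniform bound on the fluctuations. He and Severini (2010) use this comparison to localize multiple change points on the line. Lemma 2.1 makes it available on a convex boundary.

For later use, put $r_x=\{M(x)/\gamma\}^{1/2}$ and
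$$
Z(x)=B(x,4r_x)\times[-17M(x),17M(x)],\qquad J(x)=\sum_{\text{points in }Z(x)}(1+|\xi_i|).
$$
Under (3), the part of $[\varphi]$ over $B(x,4r_x)$ lies in $Z(x)$. Splitting according to the dyadic size of $M(x)$ and applying the Cauchy–Schwarz inequality gives
$$
E|Z(x)|+EJ(x)^2\le c'. \tag{4}
$$

The constant $\lambda$ comes from the *standard model*, in which $V=\mathbb R^m$, $q(x)=|x|^2/2$, $a=1$, $z_0=\infty$ and the points are Poisson. For an open cube $Q$, let $\Phi(Q)$ be the class of admissible functions with compact support in $Q$. Write $S(\varphi)$ for $S([\varphi])$, and define
$$
F_L=\max_{\varphi\in\Phi((0,L)^m)}S(\varphi).
$$

Given a pair $g=(g_0,g_1)$ of bounded functions, put $U_i=g_j(W_i)$ when $W_i$ has law $P_j$. Define $U(A)$ and $U(\varphi)$ by summing the $U_i$ in place of the marks. Let $F_L(s)$ be the maximum above with marks $\xi_i+sU_i$.

**Lemma 2.3.** *Suppose that Assumption 2.2 holds.*

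*(I) For small $|s|$, $L^{-m}F_L(s)$ converges in $L^1$ to the finite constant $\lambda_g(s)=\sup_L L^{-m}EF_L(s)$. The function $\lambda_g$ is convex, and $\lambda=\lambda_g(0)$ does not depend on $g$.*

*(II) If $d\le3$ and Assumption 2.3 holds, then $\lambda_g$ is differentiable at zero whenever $g_0$ and $g_1$ are smooth and compactly supported.*

Part (I) rests on superadditivity, which Ambrus and Bárány (2009) use for longest convex chains in the plane. Part (II) is the Aizenman–Wehr step. Dario, Harel and Peled (2024) give a general treatment of that method for lattice systems.

## 3. An example

Suppose that $Y_i=1_K(X_i)+\sigma\varepsilon_i$, with independent standard normal errors. Maximum likelihood is then least squares, and we may take $W_i=Y_i-1/2$. For every $\sigma>0$, Theorem 2.2 gives
$$
E|\hat K_n\triangle K|\sim2\pi\rho_2(\sigma)(b_1b_2)^{1/3}n^{-2/3}
$$
for an ellipse with semi-axes $b_1,b_2$, and
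$$
E|\hat K_n\triangle K|\sim4\pi\rho_3(\sigma)(b_1b_2b_3)^{1/2}n^{-1/2}
$$
for an ellipsoid with semi-axes $b_1,b_2,b_3$. Here $\rho_d(\sigma)$ is the constant in (1).

By the affine isoperimetric inequality (Schneider (2014)), ellipsoids maximize $\Omega$ at a given volume. They are therefore asymptotically least favourable among the bodies of that volume covered by Theorem 2.2. Comparison with Schütt (1994) also shows that noise multiplies the asymptotic risk of the convex hull by a factor that does not depend on $K$.

Theorem 2.1 measures the overfitting in every dimension. The residual sum of squares is $\sigma^2\sum_i\varepsilon_i^2-2\Lambda_n$, so the maximum likelihood estimator of the variance satisfies
$$
E\hat\sigma^2=\sigma^2-\{2\lambda\Omega(K)+o(1)\}n^{-2/(d+1)}.
$$
Its bias is negligible on the scale $n^{-1/2}$ only when $d=2$.

## 4. Discussion

For smooth convex regions in dimensions two and three, the first-order risk of maximum likelihood factors into a noise constant and the affine surface area.

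For $d\ge4$, we have not proved (1) for a prescribed noise law, such as the normal law. The proof of Lemma 2.3(II) requires the boundary size $L^{m-1}$ of a cube to be at most of the order $L^{m/2}$ of its random fluctuations. We do not know whether the exceptional sets in Theorem 2.3 are empty.

The constants are characterized through the standard model but are not evaluated in closed form. It would also be of interest to treat arbitrary convex bodies, as Schütt (1994) does without noise, and to find the limiting distribution of the centred loss.

## Appendix A: Local coordinates and preliminary bounds

We start with an elementary uniform bound. Consider marked points as in Section 2, with intensity $\tau$ on a subset of a fixed ball and zero elsewhere. Let $\mathcal A$ be the class of symmetric differences of two convex sets that are contained in this subset. For each $\eta>0$,
$$
P\{S(A)\ge-1\text{ for some }A\in\mathcal A\text{ with }|A|\ge\eta\}\le c'e^{-c\tau}. \tag{A.1}
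$$

To see this, take a grid of mesh $\epsilon$. Let $A^-$ be the union of the grid cubes contained in $A$, and let $A^+$ be the union of those meeting $A$. Every cube of $A^+\setminus A^-$ meets the boundary of one of the two convex sets. Hence $|A^+\setminus A^-|=O(\epsilon)$, uniformly in $A$. Moreover,
$$
S(A)\le S(A^-)+\sum_{\text{points in }A^+\setminus A^-}|\xi_i|.
$$
For a sufficiently small fixed $\epsilon$, the right side has mean at most $-c\tau$. There are finitely many pairs $(A^-,A^+)$, so Chernoff's inequality proves (A.1).

Next, take Cartesian coordinates $(x,y)$ at a point of $\partial K$, with the inward normal as the $y$-axis. Over a ball of fixed radius, the lower boundary of $K$ is a graph $y=q(x)$ with $aI\le q''\le a^{-1}I$. A thin tube about this graph lies in $D$ and meets $K$ exactly where $z=y-q(x)\ge0$. We call the tube a chart. Its *inner half* is the part over the concentric ball of half the radius. Fix finitely many charts whose inner halves cover $\partial K$.

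In each chart, rescale by
$$
(x,z)\mapsto(n^{1/(d+1)}x,\ n^{2/(d+1)}z),
$$
and rescale $q$ accordingly. The Hessian bounds are unchanged, and the design points now have unit intensity.

Fix a small $\delta>0$. By Blaschke's selection theorem, if $|C\triangle K|$ is small enough, then $C\triangle K$ lies within distance $\delta$ of $\partial K$. By (A.1), there is thus an event $\mathcal E_n$, with $P(\mathcal E_n^c)\le c'e^{-cn}$, on which this inclusion holds for every $C$ with $T(C)\ge T(\hat K_n)-1$.

In each chart, such a $C$ has the form $\{z\ge\varphi(x)\}$, where $\varphi$ is admissible and $\|\varphi\|_\infty\le c'\delta n^{2/(d+1)}$. Convexity of a function is a local property. An admissible change of $\varphi$ on a compact subset, staying in the tube, therefore produces another convex subset of $D$. It follows that $\varphi$ is nearly optimal. For small $\delta$, (3) then holds at every $x$ in the inner half.

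The bases of the rescaled inner halves are covered by $O(n^\beta)$ unit balls. Consequently, (4) gives
$$
E\sum_{i:X_i\in\hat K_n\triangle K}(1+|\xi_i|)^2=O(n^\beta),\qquad E|\hat K_n\triangle K|=O(n^{\beta-1}). \tag{A.2}
$$
Here and below, the contribution of $\mathcal E_n^c$ is exponentially small by the Cauchy–Schwarz inequality. All these statements also hold when the sample size is Poisson with mean $n$.

## Appendix B: Technical details

**Proof of Lemma 2.1.** Put $u=q+\varphi$ and $O=V\cap\bigcup_{x\in\Gamma}B(x,3r_x)$. Let $\tilde u$ be the supremum of the tangent planes of $q$ at points of $O$ and the supporting planes of $u$ at points of $V\setminus O$.

This function is convex and is at most $\max(u,q)$. It is at least $q$ on $O$ and at least $u$ off $O$. Thus $\tilde u-q$ is a reduction of $\varphi$.

Let $y\in V\cap B(x,2r_x)$. Suppose that a supporting plane $\ell$ of $u$ at some $y_0\notin O$ satisfies $\ell(y)>q(y)$. Then $t=|y-y_0|\ge r_x$. The segment $[y,y_0]$ lies within distance $3t$ of $x$, so $|\varphi|\le10\gamma t^2$ on it. At its midpoint $y_1$, strong convexity gives
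$$
-10\gamma t^2\le(q-\ell)(y_1)\le\tfrac12\{(q-\ell)(y)+(q-\ell)(y_0)\}-\frac{at^2}{8}\le5\gamma t^2-\frac{at^2}{8}.
$$
This contradicts $a=128\gamma$. Hence $\tilde u(y)=q(y)$.

Finally, let $y$ lie outside all the balls $B(x,4r_x)$, and take $y_0\in V\cap B(x,3r_x)$. Now $t=|y-y_0|\ge r_x$ and $|y-x|\le4t$, so $|\varphi(y)|\le17\gamma t^2$. At $y$, the tangent plane of $q$ at $y_0$ is at most $q(y)-at^2/2\le u(y)$. Hence $\tilde u(y)=u(y)$. ∎

**Proof of Lemma 2.2.** If $\varphi$ is admissible, then $\varphi+|\cdot|^2/(2a)$ is convex. Therefore, for $H>0$,
$$
\begin{aligned}
\varphi(y)\ge H&\quad\Longrightarrow\quad\varphi(y+e)+\varphi(y-e)\ge2H-|e|^2/a,\\
\varphi(y)\le-H&\quad\Longrightarrow\quad\varphi(y+2e)-2\varphi(y+e)\ge H-|e|^2/a.
\end{aligned}
$$
Integrating over $|e|^2<aH/2$ shows that
$$
|\varphi(y)|\ge H\quad\Longrightarrow\quad\int_{B(y,\sqrt{2H})}|\varphi|\ge c_0H^{(d+1)/2}, \tag{B.1}
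$$
provided that the ball lies in $V$. Here $c_0>0$ depends only on $a$ and $d$.

For $k\ge0$, let $\mathcal B_k(x)$ be the event that some set $A\subset V\times(-z_0,z_0)$ has the following properties:

- $A\subset B(x,4(2^k/\gamma)^{1/2})\times[-17\cdot2^k,17\cdot2^k]$;
- $|A|\ge c_02^{(k-1)(d+1)/2}$ and $S(A)\ge-1$;
- the shear $(y,z)\mapsto(y,z+|y-x|^2/(2a))$ maps $A$ to a symmetric difference of two convex sets.

The shear preserves volume. After it, divide $y-x$ by $2^{k/2}$ and the last coordinate by $2^k$. Then (A.1) applies with $\tau=2^{k(d+1)/2}$. Thus
$$
M(x)=\sup\bigl(\{d\}\cup\{2^k:\mathcal B_k(x)\text{ occurs}\}\bigr)
$$
has the stated tail. Decreasing the marks can only shrink the events $\mathcal B_k(x)$.

Let $\varphi$ and $x$ be as in the lemma, and put $h=\sup_y\{|\varphi(y)|-\gamma|y-x|^2\}$. We must show that $h\le M(x)$, and may assume that $h>1$. By the condition on $x$, the supremum is attained at some $y_*$.

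Put $H=|\varphi(y_*)|\ge h$ and $r=(H/\gamma)^{1/2}$, so that $|y_*-x|\le r$. Apply Lemma 2.1 with $\Gamma=\{x\}$ and radius $r$. The reduction $\tilde\varphi$ vanishes on $B(x,2r)$ and equals $\varphi$ outside $B(x,4r)$, whose closure lies in $V$.

The set $A=[\varphi]\setminus[\tilde\varphi]$ is the symmetric difference of the epigraphs of $\varphi$ and $\tilde\varphi$, which the shear makes convex. It lies in $B(x,4r)\times[-17H,17H]$. By (B.1) at $y_*$, its volume is at least $c_0H^{(d+1)/2}$. Near optimality gives $S(A)\ge-1$. Hence $\mathcal B_k(x)$ occurs for the $k$ with $2^{k-1}<H\le2^k$, and $h\le M(x)$. ∎

**Proof of Lemma 2.3.** *Part (I).* Every $\varphi\in\Phi((0,L)^m)$ satisfies $|\varphi|\le mL^2/2$. The lower bound follows from a tangent plane at a boundary point of the cube. The upper bound at $x$ follows from the maximum principle for the convex function $\varphi+|\cdot-x|^2/2$. Thus only finitely many points matter, and $F_L(s)$ is attained and integrable.

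For small $|s|$, the perturbed marks have negative means. A maximizer is nearly optimal, so (4) gives $EF_L(s)\le c'L^m$ for $L\ge1$.

The sum of admissible functions with disjoint compact supports is admissible. Hence $F_L(s)$ dominates a sum of $\lfloor L/R\rfloor^m$ independent copies of $F_R(s)$. It follows that $L^{-m}EF_L(s)$ converges to its supremum $\lambda_g(s)$. The law of large numbers also gives $E\{\lambda_g(s)-L^{-m}F_L(s)\}_+\to0$. These two facts imply convergence in $L^1$. Convexity is inherited from $F_L(s)$.

*Part (II).* We may assume that $|g_j|\le1$. Let $\alpha_-$ and $\alpha_+$ be the one-sided derivatives of $\lambda_g$ at zero, and suppose that $\alpha_+-\alpha_-=6\eta>0$.

Choose $s_0\in(0,1]$ so that the marks $\xi_i+s_0$ have negative means, and construct $M$ from these marks. Then (3) holds for the maximizers of $S_s=S+sU$ in every cube, for all $|s|\le s_0$. By construction, $M$ and $J$ commute with horizontal translations of the marked Poisson process.

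Choose $H$ such that $E[J(0);17M(0)>H]<\eta$. For an integer $L$, put $Q=(0,L)^m$, $v=L^m$ and
$$
B_L=\sum_{x\in\mathbb Z^m\cap\partial Q}J(x),\qquad R_L=\sum_{x\in\mathbb Z^m\cap\bar Q}J(x)1\{17M(x)>H\}.
$$
Then $EB_L=o(v)$. With $b=4EJ(0)+1$, we also have
$$
P\{B_L\le b\sqrt v,\ R_L\le\eta v\}\to1. \tag{B.2}
$$
Indeed, translations of the Poisson process are mixing, so the ergodic theorem gives the bound on $R_L$. When $m=2$, the ergodic theorem along the four sides gives $B_L/L\to4EJ(0)$ in probability. When $m=1$, $EB_L$ is bounded. This is the only use of $d\le3$.

We next show that a large cube has almost maximizing functions corresponding to both derivatives. Let $\mathcal N(s)$ consist of the $\varphi\in\Phi(Q)$ such that
$$
S_s(\varphi)\ge F_L(s)-B_L
$$
and such that at most $R_L$ points of $[\varphi]$ have $|z|>H$. By (3), this class contains the maximizers. Let $u_+(s)$ and $u_-(s)$ be the largest and smallest values of $U$ on it.

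Fix $0<s\le s_0$ and an integer $k$, and let $\psi$ maximize $S_s$ over $\Phi((0,kL)^m)$. Then
$$
sU(\psi)\ge F_{kL}(s)-F_{kL}(0). \tag{B.3}
$$
Apply Lemma 2.1 to $\psi$ with $\Gamma=\mathbb Z^m\cap\partial Q$. The reduction $\tilde\psi$ vanishes near $\partial Q$, and $S_s(\psi)\le S_s(\tilde\psi)+B_L$.

Put $\varphi=\tilde\psi1_Q$. For any $\chi\in\Phi(Q)$, the function $\tilde\psi-\varphi+\chi$ competes with $\psi$. Therefore $S_s(\varphi)\ge S_s(\chi)-B_L$. Together with (3) for $\psi$, this shows that $\varphi\in\mathcal N(s)$. Moreover,
$$
u_+(s)\ge U(\varphi)\ge U\bigl([\psi]\cap(Q\times\mathbb R)\bigr)-B_L.
$$

The same argument applies to each of the $k^m$ translates of $Q$ in the large cube. Sum over them, take expectations, use (B.3), and let $k\to\infty$. This gives
$$
Eu_+(s)\ge v\,\frac{\lambda_g(s)-\lambda_g(0)}s-EB_L\ge v\alpha_+-EB_L.
$$
The sets $[\varphi]$, $\varphi\in\Phi(Q)$, pick out only finitely many sets of points. Hence $\limsup_{s\downarrow0}u_+(s)\le u_+(0)$. All these variables are dominated by a Poisson count, so Fatou's lemma gives $Eu_+(0)\ge v\alpha_+-o(v)$.

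In the other direction, for every $s\in(0,s_0]$,
$$
s\,u_+(0)\le F_L(s)-F_L(0)+B_L.
$$
Use Part (I), letting first $L\to\infty$ and then $s\downarrow0$. We obtain $E\{u_+(0)/v-\alpha_+\}_+\to0$. It follows that $u_+(0)/v\to\alpha_+$ in $L^1$. Replacing $g$ by $-g$ gives $u_-(0)/v\to\alpha_-$.

Let $U_H$ be the sum $U$ restricted to points with $|z|\le H$. By (B.2), with probability tending to one there are $\varphi_+,\varphi_-\in\Phi(Q)$ such that
$$
S(\varphi_\pm)\ge F_L-b\sqrt v,\qquad U_H(\varphi_+)\ge(\alpha_+-2\eta)v,\qquad U_H(\varphi_-)\le(\alpha_-+2\eta)v. \tag{B.4}
$$

Finally, fix $t>2b/\eta$. Form a second configuration, denoted by primes, by replacing $\xi_i$ with $\xi_i+tU_i/\sqrt v$ at the points of $Q\times[-H,H]$. This applies the maps $w\mapsto w\pm tg_j(w)/\sqrt v$ to the scores.

By Assumption 2.3 and the compact support of $g_j$, the transformed score law has density $1+O(v^{-1/2})$ with respect to $P_j$, uniformly in $w$. The number of points involved is Poisson with mean $2Hv$. The likelihood ratio of the two configurations therefore has second moment $\exp\{2Hv\,O(v^{-1})\}=O(1)$. By the Cauchy–Schwarz inequality, the event (B.4) also has probability tending to one for the second configuration.

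Take $\varphi_+$ from the first configuration and $\varphi_-'$ from the second. Since $S'=S+tU_H/\sqrt v$, adding the inequalities
$$
S(\varphi_+)\ge S(\varphi_-')-b\sqrt v,\qquad S'(\varphi_-')\ge S'(\varphi_+)-b\sqrt v
$$
gives
$$
U_H(\varphi_+)-U_H(\varphi_-')\le2bv/t<\eta v.
$$
On the other hand, the $g_j$ are Lipschitz, so $\sup_\varphi|U_H'(\varphi)-U_H(\varphi)|=O_p(\sqrt v)$. By (B.4), the same difference is at least $2\eta v-O_p(\sqrt v)$. This contradiction proves Part (II). ∎

**Proof of Theorem 2.1.** Suppose first that the sample size is Poisson with mean $n$, and fix $\eta\in(0,1/2)$.

Choose finitely many disjoint closed patches that cover all of $\partial K$ except for area at most $\eta$. Each patch is to be a graph in the inner half of a chart, over a parallelepiped $G$, with the following property. For some positive definite matrix $\Sigma$, the set $\Sigma^{1/2}G$ is a cube and
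$$
(1-\eta)\Sigma\le q''\le(1+\eta)\Sigma\quad\text{on }G.
$$
Such patches exist because $q''$ is continuous: divide the boundary into small pieces and pack each with parallelepipeds. In graph coordinates, $\kappa^{1/(d+1)}d\mathcal H^{d-1}=(\det q'')^{1/(d+1)}dx$. Hence
$$
\Omega_\eta:=\sum_{\text{patches}}(\det\Sigma)^{1/(d+1)}|G|\to\Omega(K)\qquad\text{as }\eta\to0.
$$

Let $G_n$ be the interior of the rescaled parallelepiped, which has volume $n^\beta|G|$. With $t=(\det\Sigma)^{-1/(2d+2)}$, the map
$$
(x,z)\mapsto(t\Sigma^{1/2}x,\ t^2z)
$$
preserves volume and takes the model with constant Hessian $\Sigma$ to the standard model. It takes $G_n$ to a cube of volume $(\det\Sigma)^{1/(d+1)}|G_n|$. By Lemma 2.3(I), for constant Hessian $(1\pm\eta)\Sigma$ the expected maximum over admissible functions supported in $G_n$ is
$$
\{\lambda(1\pm\eta)^\beta(\det\Sigma)^{1/(d+1)}|G|+o(1)\}n^\beta. \tag{B.5}
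$$

For the lower bound, use the Hessian $(1-\eta)\Sigma$, and pack $G_n$ with cells corresponding to standard cubes of fixed side $L$. Take a maximizer in each cell and add these functions. The sum is admissible for the actual $q$ and is bounded independently of $n$.

For large $n$, the resulting changes to $K$ occupy disjoint thin tubes. Making them one patch at a time gives a convex subset of $D$. Consequently,
$$
\liminf_n n^{-\beta}E\Lambda_n\ge(1-\eta)^\beta\,\Omega_\eta\,L^{-m}EF_L.
$$
Now let $L\to\infty$ and $\eta\to0$.

For the upper bound, work on $\mathcal E_n$, and let $\varphi$ represent $\hat K_n$ in the chart of a patch. Apply Lemma 2.1 with $\Gamma$ a $1$-net of $\partial G_n$ having $O(n^{(m-1)/(d+1)})$ points. The reduction $\tilde\varphi$ vanishes near $\partial G_n$. Thus $\tilde\varphi1_{G_n}$ has compact support in $G_n$ and is admissible for the Hessian $(1+\eta)\Sigma$. Also,
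$$
S\bigl([\varphi]\cap(G_n\times\mathbb R)\bigr)\le S(\tilde\varphi1_{G_n})+\sum_{x\in\Gamma}J(x).
$$
The first term on the right is bounded in expectation by (B.5), with the plus sign. The second has expectation $o(n^\beta)$.

Choose $\delta$ in Appendix A small enough for the given patches. The parts of $\hat K_n\triangle K$ over different patches are then disjoint. The remainder lies over a small neighbourhood of the uncovered boundary. That neighbourhood is covered by at most $c'\eta n^\beta$ rescaled unit balls for large $n$, with $c'$ independent of $\eta$. By (4),
$$
\limsup_n n^{-\beta}E\Lambda_n\le\lambda(1+\eta)^\beta\Omega_\eta+c'\eta.
$$
Letting $\eta\to0$ proves the result for a Poisson sample.

For fixed sample sizes, write $\mu_k=E\Lambda_k$. Keeping $\hat K_k$ when an observation is added gives
$$
\mu_{k+1}\ge\mu_k-c'E|\hat K_k\triangle K|.
$$
Keeping $\hat K_{k+1}$ when a randomly chosen observation is deleted gives $\mu_k\ge k\mu_{k+1}/(k+1)$. By (A.2), $|\mu_{k+1}-\mu_k|=O(k^{\beta-1})$. If $\Pi$ is Poisson with mean $n$, it follows that
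$$
E|\mu_\Pi-\mu_n|\le c'(1+E|\Pi^\beta-n^\beta|)=o(n^\beta).
$$
The limit therefore holds for fixed sample sizes too.

Finally, $\Phi((0,1)^m)$ contains a non-zero $\varphi\ge0$. If $P_1((-\infty,0))>0$, then with positive probability $[\varphi]$ contains exactly one point and that point has a positive mark. Since $F_1\ge0$, we get $\lambda\ge EF_1>0$. ∎

**Proof of Theorem 2.2.** Besides Assumptions 2.1 and 2.2, we use only two facts: the conclusion of Lemma 2.3(II), and that $P_0,P_1$ are atomless with full support.

Let $\Lambda_n(s)$ be the maximum of $S(C\triangle K)+sU(C\triangle K)$. Then $\Lambda_n(s)\ge\Lambda_n+sU(\hat K_n\triangle K)$. Apply Theorem 2.1 for small $s$ of both signs. Whenever $\lambda_g$ is differentiable at zero, this gives
$$
n^{-\beta}EU(\hat K_n\triangle K)\to\lambda_g'(0)\,\Omega(K). \tag{B.6}
$$

Take smooth, compactly supported $g_j$ with values in $[0,1]$ and equal to one on $[-t,t]$. By (A.2),
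$$
0\le EN_n-EU(\hat K_n\triangle K)\le c'n^\beta/t.
$$
Letting $t\to\infty$ proves (2), with $\nu$ the limit of the corresponding derivatives. In particular, $\nu$ does not depend on $K$. The Cauchy–Schwarz inequality and (A.2) give $(E\Lambda_n)^2\le c'n^\beta EN_n$, so $\nu>0$.

To prove (1), we measure volume with observations whose scores are slightly negative. For a sample of size $n$ and $p\in D$, define
$$
\theta_n(p)=\max_{C\not\ni p}T(C)-\max_{C\ni p}T(C).
$$
The optimal set of design points is almost surely unique, and $\hat K_n$ is its hull. Hence $p\in\hat K_n$ if and only if $\theta_n(p)<0$. Also, almost surely, $X_{n+1}\in\hat K_{n+1}$ if and only if $W_{n+1}>\theta_n(X_{n+1})$.

For $0<t\le1$, choose smooth $g_j\ge0$, supported in $(-t,0)$, with $\int g_j\,dP_j=1$. For $w\in(-t,0)$, the conditions $w>\theta_n(p)$ and $\theta_n(p)<0$ agree unless $p$ belongs to
$$
A_n(t)=\{p:-t<\theta_n(p)<0\}.
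$$
By exchangeability, with $U$ summed over all $n+1$ observations,
$$
\left|\frac{EU(\hat K_{n+1}\triangle K)}{n+1}-E|\hat K_n\triangle K|\right|\le E|A_n(t)|. \tag{B.7}
$$
We claim that
$$
\lim_{t\downarrow0}\limsup_{n\to\infty}n^{1-\beta}E|A_n(t)|=0. \tag{B.8}
$$

Work on $\mathcal E_n$, and let $p\in A_n(t)$. There is a closed convex $C$ with $p\in\hat K_n\setminus C$ and $T(C)>T(\hat K_n)-t$. Both sets satisfy (3) in the charts. Thus $p$ has rescaled coordinates $(x,z)$ in the inner half of some chart, with $|z|\le M(x)$.

Choose a closed half-space that contains $p$ and is disjoint from $C$. It contains a vertex $X_i$ of $\hat K_n$, and the segment from $p$ to $X_i$ lies in $\hat K_n\setminus C$.

Along this segment, the height $z$ is an affine function minus $q$. It lies between the two admissible functions representing $\hat K_n$ and $C$. For an initial part of horizontal length $l$ within the chart, the midpoint inequality gives $al^2/8\le2\sup|z|$. For small $\delta$, this prevents the segment from leaving the chart. Together with (3), it also gives
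$$
al^2/8\le2\{M(x)+\gamma l^2\}.
$$
Hence $l\le r_x$, and $X_i\in Z(x)$.

Let $\theta^{(i)}$ be the function $\theta$ computed without observation $i$. Since $X_i\in\hat K_n\setminus C$,
$$
0\le W_i-\theta^{(i)}(X_i)<t.
$$
Given all locations and all other scores, this event has probability at most
$$
\omega(t)=\max_{j}\sup_wP_j([w,w+t]).
$$
The laws are atomless, so $\omega(t)\to0$ as $t\downarrow0$.

On $\{M(x)\le h\}$, the cylinder $Z(x)$ lies in a deterministic cylinder of volume $O(h^{(d+1)/2})$. Take a union bound over $i$ and integrate over $z$ and $x$. Since rescaling multiplies volume by $n$, we obtain
$$
\limsup_n n^{1-\beta}E|A_n(t)|\le c'\{e^{-ch}+h^{(d+3)/2}\omega(t)\}.
$$
Here the first term bounds the contribution of $E[2M(x);M(x)>h]$. Letting $t\downarrow0$ and then $h\to\infty$ proves (B.8).

Now (B.6)–(B.8) imply (1), because $1-\beta=2/(d+1)$. The constant $\rho$ is the limit of $\lambda_g'(0)$ as $t\downarrow0$, and so does not depend on $K$. It is finite by (A.2).

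It remains to show that $\rho>0$. Let $\varphi$ represent $\hat K_n$ in a chart. Suppose that $B(x,1)\times[-1,1]$ contains no design point, an event whose probability is bounded away from zero. Then $|\varphi|\ge a/5$ somewhere on the closed unit ball about $x$.

Indeed, suppose not, and let $\ell$ be the tangent plane of $q$ at $x$. The convex function $q+\varphi-\ell$ is less than $a/5$ at $x$ and greater than $a/2-a/5$ on the unit sphere about $x$. Its minimum is therefore attained only inside the ball. This produces a vertex of $\hat K_n$ in the empty cylinder, which is impossible.

By (B.1), $E\int_{B(x,2)}|\varphi|\ge c$ for large $n$. Summing over at least $cn^\beta$ disjoint balls gives $\rho>0$. ∎

**Proof of Theorem 2.3.** For Part (I), multiplying all scores by a positive constant does not change $\hat K_n$. We may therefore take the marks to be $\zeta_i+s$, where the $\zeta_i$ are independent standard normal variables and $s=-1/(2\sigma)$.

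The constant in Theorem 2.1 is a finite convex function of $s<0$. It is thus differentiable outside a countable set, which does not depend on $K$. At every other $s$, (B.6) with $g_0=g_1=1$ gives (2). Positivity of $\nu$ follows as before.

For Part (II), take a sufficiently small open ball about zero in $\mathcal G$. On this ball, the maps $w\mapsto w+g_j(w)$ are increasing diffeomorphisms. The laws $P_j^g$ are atomless, have full support and satisfy Assumption 2.2.

The corresponding constant $\lambda$ is a convex function of $g$, since the marks are affine in $g$. It is non-negative, and it is bounded above by the constant for the marks $\xi_i+s_0$, where $s_0$ is the radius of the ball. Hence it is continuous.

Mazur's theorem states that a continuous convex function on an open convex subset of a separable Banach space is Gâteaux differentiable on a dense $G_\delta$ subset; see Phelps (1993). Let $g$ belong to this subset. If $h_0,h_1$ are smooth and compactly supported, then the pair of functions $w\mapsto\pm h_j(w+g_j(w))$ belongs to $\mathcal G$ for either choice of each sign. The conclusion of Lemma 2.3(II) therefore holds for $P_0^g,P_1^g$, and the proof of Theorem 2.2 applies. ∎

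## References

Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* **130** 489–528.

Ambrus, G. and Bárány, I. (2009). Longest convex chains. *Random Structures Algorithms* **35** 137–162.

Bárány, I. (1992). Random polytopes in smooth convex bodies. *Mathematika* **39** 81–92.

Brunel, V.-E. (2013). Adaptive estimation of convex polytopes and convex sets from noisy data. *Electron. J. Stat.* **7** 1301–1327.

Brunel, V.-E. (2018). Methods for estimation of convex sets. *Statist. Sci.* **33** 615–632.

Calder, J. and Smart, C.K. (2020). The limit shape of convex hull peeling. *Duke Math. J.* **169** 2079–2124.

Calka, P., Schreiber, T. and Yukich, J.E. (2013). Brownian limits, local limits and variance asymptotics for convex hulls in the ball. *Ann. Probab.* **41** 50–108.

Dario, P., Harel, M. and Peled, R. (2024). Quantitative disorder effects in low-dimensional spin systems. *Comm. Math. Phys.* **405**.

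Han, Q. (2021). Set structured global empirical risk minimizers are rate optimal in general dimensions. *Ann. Statist.* **49** 2642–2671.

He, H. and Severini, T.A. (2010). Asymptotic properties of maximum likelihood estimators in models with multiple change points. *Bernoulli* **16** 759–779.

Imry, Y. and Ma, S.-K. (1975). Random-field instability of the ordered state of continuous symmetry. *Phys. Rev. Lett.* **35** 1399–1401.

Korostelev, A.P. and Tsybakov, A.B. (1993). *Minimax Theory of Image Reconstruction*. New York: Springer.

Mammen, E. and Tsybakov, A.B. (1995). Asymptotical minimax recovery of sets with smooth boundaries. *Ann. Statist.* **23** 502–524.

Phelps, R.R. (1993). *Convex Functions, Monotone Operators and Differentiability*, 2nd ed. Berlin: Springer.

Rényi, A. and Sulanke, R. (1963, 1964). Über die konvexe Hülle von $n$ zufällig gewählten Punkten, I and II. *Z. Wahrsch. Verw. Gebiete* **2** 75–84 and **3** 138–147.

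Schneider, R. (2014). *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge: Cambridge Univ. Press.

Schütt, C. (1994). Random polytopes and affine surface area. *Math. Nachr.* **170** 227–249.
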